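\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}

\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tr}{tr}

\title{A quadratic inequality for two-forms\\ and volumes of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

Let $X$ be a smooth complex projective variety, and let $v(X)$ be the volume
of $K_X$. For subspaces $U_1,U_2\subset H^0(X,\Omega^2_X)$, we denote by
\[
U_1\wedge U_2\subset H^0(X,\Omega^4_X)
\]
the span of the products $\sigma_1\wedge\sigma_2$ with $\sigma_i\in U_i$.

\begin{Thm}\label{main}
Let $V\subset H^0(X,\Omega^2_X)$ be any subspace. Then there are subspaces
$U_1\subset U_2\subset V$ such that $U_1\wedge U_2=0$ and
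\[
\codim_VU_1+\codim_VU_2\le 6\sqrt{\dim (V\wedge V)}.
\]
In particular, if $\sigma\wedge\sigma\ne0$ for every nonzero holomorphic
$2$-form $\sigma$, then
\[
h^{4,0}(X)\ge\Bigl(\frac{h^{2,0}(X)}6\Bigr)^2.
\]
\end{Thm}

\begin{Thm}\label{volume}
For every $n\ge4$ there is a constant $c_n$ with the following property.
If $X$ is of general type and of dimension $n$, then $H^0(X,\Omega^2_X)$ has a
subspace $U$ of codimension at most $c_n\sqrt{v(X)}$ with $U\wedge U=0$.
If moreover
\[
h^{2,0}(X)>2c_n\sqrt{v(X)},
\]
then at least one of the following holds.

\textup{(a)} There is a possibly singular foliation of codimension one on $X$
on whose leaves all forms in $U$ vanish.

\textup{(b)} A smooth birational model of $X$ has a surjective morphism with
connected fibers to a smooth projective variety of dimension $1$, $2$ or $3$,
whose general fiber $F$ satisfies
\[
v(X)\ge\frac{h^{2,0}(X)\,v(F)}{24(5n)^n}.
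\]
\end{Thm}

Theorem~\ref{main} is a counterpart for $2$-forms of the Castelnuovo--de Franchis
inequality for $1$-forms; see \cite{LP} for the latter in higher dimension.
The constant $6$ is optimal (Remark~\ref{sharp}).
Under the hypothesis of the last assertion, a dimension count gives
$h^{4,0}\ge h^{2,0}$, and we know of no earlier superlinear bound.
Chen and Jiang \cite{CJ} bounded each $h^{k,0}(X)$ linearly in $v(X)$, and
products with a surface show that linear growth occurs for $k=2$.
By Theorem~\ref{volume}, growth faster than $\sqrt{v(X)}$ forces a foliation or a
fibration. The inequality in (b) is a form of Kawamata's product formula
\cite{K} in which the number of $2$-forms replaces the volume of the base, and
the fibration is part of the conclusion.

The main step is Theorem~\ref{key}, an index theorem for classes of codimension
two. Until the proof of Theorem~\ref{main} we assume that $\dim X=4$.
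A \emph{model} of $X$ is a smooth projective variety with a birational morphism
to $X$. Forms and classes are pulled back to models without change of notation.
All $(1,1)$-classes are real, but they need not be algebraic.

We use three standard tools. The first is the mixed Hodge index theorem
(see \cite{DN}): for nef classes $B_1,B_2$, the quadratic form
$D\mapsto D^2B_1B_2$ on $H^{1,1}$ has at most one positive eigenvalue.
It gives the Khovanskii--Teissier inequalities for nef classes: the sequence
$B_1^jB_2^{4-j}$ is log-concave, and $B_1B_2B_3B_4\ge\prod(B_i^4)^{1/4}$.
In particular,
\begin{equation}\label{KT}
S^4\le(P^3S)^4\qquad\text{if $P$ and $S$ are nef and $P^4=1$.}
\end{equation}

The second is the Hodge norm. For a K\"ahler class $A$ and $D\in H^{1,1}$, put
\begin{equation}\label{norm}
|D|_A^2=16\frac{(A^3D)^2}{A^4}-12A^2D^2.
\end{equation}
Let $\omega$ be any K\"ahler form in $A$. Then $|D|_A^2$ is the minimum of
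$\int|\eta|_\omega^2\,\omega^4$ over the $(1,1)$-forms $\eta$ representing $D$,
where $|\eta|^2_\omega$ is the sum of the squares of the eigenvalues.
This follows from the Lefschetz decomposition of the harmonic representative.
Hence, for a closed $(2,2)$-form $\Theta$,
\begin{equation}\label{bound}
|\Theta\, D D'|\le C\sup|\Theta|_\omega\cdot|D|_A|D'|_A
\end{equation}
with an absolute constant $C$. For a real class $\gamma\in H^{2,2}$ we have
\begin{equation}\label{HR}
\gamma^2\ge\frac{(\gamma A^2)^2}{A^4}-12\theta^2,\qquad
\theta=\sup\{|\gamma AD| : A^3D=0,\ |D|_A\le1\}.
\end{equation}
Indeed, write $\gamma=\lambda A^2+AD_0+\gamma_0$ with $D_0$ and $\gamma_0$
primitive. The summands are orthogonal, and $\gamma_0^2\ge0$ by the
Hodge--Riemann relations. Since $|D_0|_A^2/12=-A^2D_0^2=-\gamma AD_0$, we have
$|D_0|_A\le12\theta$, and \eqref{HR} follows.

The third is Fujita approximation \cite{F} for $(1,1)$-classes on a smooth
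projective fourfold $Z$. The function $\vol$ on $H^{1,1}(Z)$ is continuous and
homogeneous of degree $4$. It is positive exactly on the big cone, and
$\vol(\alpha)=\alpha^4$ for nef $\alpha$ (\cite{B}).
By Witt Nystr\"om's theorem \cite{W}, it is differentiable at every big class
$\alpha$, with derivative $4\langle\alpha^3\rangle$, where
$\langle\alpha^3\rangle\in H^{3,3}(Z)$ is the positive intersection product.
There are models $\pi_j:Z_j\to Z$ and decompositions $\alpha=R_j+N_j$, with
$R_j$ a K\"ahler class and $N_j$ an effective $\mathbb R$-divisor, such that
\begin{equation}\label{Fujita}
R_j^4\to\vol(\alpha),\qquad \pi_{j*}(R_j^3)\to\langle\alpha^3\rangle
\end{equation}
(\cite{B}, \cite{BDPP}). Since $\langle\alpha^3\rangle\alpha=\vol(\alpha)$ by
homogeneity, we have $R_j^3N_j\to0$.

We need the convergence in \eqref{Fujita} to hold uniformly against all classes
on the varying models.

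\begin{Lem}\label{strong}
Let $B$ be a K\"ahler class on $Z$. There are numbers $\epsilon_j\to0$ such that
\[
|R_j^3D-\langle\alpha^3\rangle\,\pi_{j*}D|\le\epsilon_j|D|_{R_j+B}
\qquad\text{for all } D\in H^{1,1}(Z_j).
\]
\end{Lem}

\begin{proof}
We drop the index $j$, and write $C$ for constants independent of $j$.
Choose a K\"ahler class $L$ on $Z$ such that $L-\alpha$ is nef, and put
$A=R+2L$. Any two K\"ahler forms on $Z$ are comparable, so the norms
$|\cdot|_{R+B}$ and $|\cdot|_A$ are comparable uniformly in $j$.
We work with the latter, using the sum of a K\"ahler form in $R$ and a fixed
K\"ahler form on $Z$ in $2L$. The number $A^4$ is bounded by \eqref{KT},
because $L^3A\le L^3(\alpha+2L)$.

Fix a norm $\|\cdot\|$ on $H^{1,1}(Z)$. Then $|D'|_A\le C\|D'\|$ for
$D'\in H^{1,1}(Z)$. Write $D=D_0+G$, where $D_0=\pi_*D$ and $G=\sum g_iE_i$ is a
combination of the exceptional prime divisors. By \eqref{bound},
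\[
|L^2D'D_0|=|L^2D'D|\le C\|D'\|\,|D|_A.
\]
The pairing defined by $L^2$ on $H^{1,1}(Z)$ is nondegenerate.
Therefore $\|D_0\|\le C|D|_A$ and $|G|_A\le C|D|_A$.
In view of \eqref{Fujita}, it is enough to prove
\begin{equation}\label{exc}
(R^3G)^2\le(R^3N)\,|G|_A^2.
\end{equation}

Let $N_0=\sum n_iE_i$ be the exceptional part of $N$. Every $n_i$ is positive,
because $N$ is negative on all contracted curves. The numbers $A^2(N-N_0)E_i$
and $A^2(L-\alpha)E_i$ are nonnegative, and $L^3E_i=0$. Hence
\[
\begin{split}
-A^2N_0E_i&\ge A^2(R-\alpha)E_i\ge A^2(R-L)E_i\\
&=(R^3+3R^2L-4L^3)E_i\ge R^3E_i.
\end{split}
\]
As in the proof of Zariski's lemma,
\[
\begin{split}
-A^2G^2&=\sum_i\frac{g_i^2}{n_i}(-A^2N_0E_i)
+\sum_{i<l}n_in_l\Bigl(\frac{g_i}{n_i}-\frac{g_l}{n_l}\Bigr)^2A^2E_iE_l\\
&\ge\sum_i\frac{g_i^2}{n_i}R^3E_i.
\end{split}
\]
The Cauchy--Schwarz inequality gives $(R^3G)^2\le(R^3N_0)(-A^2G^2)$, which
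implies \eqref{exc}.
\end{proof}

\begin{Thm}\label{key}
Let $\gamma=\sum\sigma_i\wedge\bar\sigma_i$ for finitely many holomorphic
$2$-forms $\sigma_i$ on a smooth projective fourfold $X$. Then
\[
\gamma^2\ge\inf_A\frac{(\gamma A^2)^2}{A^4},
\]
where $A$ runs over the K\"ahler classes on all models of $X$.
\end{Thm}

\begin{proof}
Put $e=\inf\gamma A^2/\sqrt{A^4}$. Since $\gamma\wedge\gamma\ge0$, we may assume
that $e>0$. The infimum need not be attained. We shall construct classes $A$
for which the term $\theta$ in \eqref{HR} is nevertheless arbitrarily small.

The product of $\gamma$ with a K\"ahler form is a positive $(3,3)$-form.
Thus $\gamma BD\ge0$ on any model if $B$ is nef and $D$ is pseudoeffective.
Fix a K\"ahler class $H$ on $X$. A pointwise comparison on $X$ gives a constant
$C_0$ such that $\gamma B^2\le C_0H^2B^2$ for all nef classes $B$ on all models.

For $\delta>0$, let $m(\delta)$ be the infimum of $\gamma(P+\delta H)^2$ over
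the K\"ahler classes $P$ on models with $P^4=1$. It does not change if we allow
all nef classes with $P^4\ge1$. We have $m(\delta)\ge e$, and $m(\delta)\to e$
as $\delta\to0$. Write $m=m(\delta)=(1+\tau)e$, and fix $\delta$ so small that
$\tau\le1$.

Take a minimizing sequence of K\"ahler classes $P_k$ on models $X_k$, with
$P_k^4=1$. We omit the index $k$ from the classes. The symbol $o(1)$ and the
word ``bounded'' refer to $k\to\infty$ with $\delta$ fixed, while $C$ denotes
absolute constants. Put
\[
M=\gamma(P+\delta H),\qquad c=MP.
\]
Then $e\le c\le m+o(1)$.

\medskip
\emph{Step 1.} We claim that
\begin{equation}\label{EL}
\delta P^3H\le\tau+o(1),\qquad MB\ge(c-o(1))P^3B,
\end{equation}
uniformly for nef classes $B$ on models of $X_k$.

Let $P^3B=1$ and $0<t\le1$. The class $P_t=(1+4t)^{-1/4}(P+tB)$ satisfies
$P_t^4\ge1$. Expanding $\gamma(P_t+\delta H)^2\ge m$, we obtain
\[
m\le\gamma(P+\delta H)^2+2t(MB-c)+Ct^2\gamma(P+\delta H+B)^2.
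\]
If $MB\le c$, the last intersection number is at most $3m+o(1)+\gamma B^2$.
Letting $t$ tend to $0$ sufficiently slowly with $k$, we conclude that
$MB\ge c-o(1)$, uniformly as long as $\gamma B^2$ is bounded.

This applies to $B=H/(P^3H)$, because $P^3H\ge(H^4)^{1/4}$. Therefore
\[
(c-o(1))\,\delta P^3H\le\delta MH\le\gamma(P+\delta H)^2-\gamma P^2
\le\tau e+o(1),
\]
which is the first inequality. For any nef $B$ with $P^3B=1$, the number
$H^2B^2$ is now bounded by \eqref{KT} applied to $H+B$. So $\gamma B^2$ is
bounded, and the second inequality follows.

\medskip
\emph{Step 2.} Following Lehmann and Xiao \cite{LX}, we minimize the linear
form $M+P^3/k$ on the set of classes $\alpha\in H^{1,1}(X_k)$ with
$\vol(\alpha)=1$. This form is positive on all nonzero pseudoeffective classes,
so the minimum $c'$ is attained at some big class $\alpha$.
Comparison with $P$ gives $c'\le c+1/k$, and differentiation gives
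\[
M+P^3/k=c'\langle\alpha^3\rangle.
\]
Apply Lemma~\ref{strong} on $X_k$ with $B=P+2\delta H$. We find a model $X_k'$
of $X_k$ and a K\"ahler class $R$ on it such that $\alpha-R$ is effective,
$R^4=1+o(1)$, and
\begin{equation}\label{root}
|(M+P^3/k-c'R^3)D|\le\frac1k|D|_A\qquad\text{for all }D\in H^{1,1}(X_k'),
\end{equation}
where
\[
A=P+R+2\delta H.
\]
By \eqref{EL},
\[
(c-o(1))P^3R\le MR\le M\alpha\le c+1/k.
\]
The sequence $P^{4-j}R^j$ is log-concave, and its end terms tend to $1$.
Hence all its terms tend to $1$. By \eqref{KT} applied to $P+R+H$, all
intersection numbers of $P$, $R$ and $H$ are bounded.

\medskip
\emph{Step 3.} Put $\Delta=P-R$. We prove by induction on $h$ that
\begin{equation}\label{mixed}
\Delta P^aR^bH^h=o(1)\qquad(a+b+h=3).
\end{equation}
The case $h=0$ was just proved. Assume the assertion for some $h\le2$, let
$a+b+h=2$, and put $Q(D,D')=DD'P^aR^bH^h$. Then $Q(\Delta,P)$ and
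$Q(\Delta,\Delta)$ are $o(1)$, while $Q(P,P)$ is bounded away from $0$.
The form $-Q$ is positive semidefinite on the orthogonal complement of $P$.
The Cauchy--Schwarz inequality for the projections of $\Delta$ and $H$ to this
complement gives $Q(\Delta,H)=o(1)$. This is the assertion for $h+1$.

Since $A^4\ge1$, formulas \eqref{norm} and \eqref{mixed} give $|\Delta|_A=o(1)$.
Together with \eqref{KT} and \eqref{EL}, they also give
\[
\begin{split}
|\delta H|_A&\le4\delta A^3H=32\,\delta H(P+\delta H)^3+o(1)\\
&\le32\bigl((P+\delta H)^4-1\bigr)+o(1)\le C\tau+o(1).
\end{split}
\]
Thus $|A-2R|_A\le C\tau+o(1)$.

\medskip
\emph{Step 4.} Represent $A$ by $\omega=\omega_P+\omega_R+2\delta\omega_H$,
where $\omega_P$, $\omega_R$ and $\omega_H$ are K\"ahler forms on $X_k$, $X_k'$
and $X$, and $\omega_H$ is fixed. Then $|\gamma|_\omega$ is bounded, because
$\omega\ge2\delta\omega_H$.

Let $D\in H^{1,1}(X_k')$ satisfy $A^3D=0$ and $|D|_A\le1$. By \eqref{bound},
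the number $P^3D$ is bounded, $\gamma\Delta D=o(1)$, and
\[
8|R^3D|=|(A^2+2AR+4R^2)(A-2R)D|\le C\tau+o(1).
\]
Since $\gamma A=2M-\gamma\Delta$, it follows from \eqref{root} that
\[
|\gamma AD|\le Ce\tau+o(1)
\]
uniformly in $D$. Now \eqref{HR} gives $\gamma^2\ge e^2-12(Ce\tau+o(1))^2$.
We let $k\to\infty$ and then $\delta\to0$.
\end{proof}

For a holomorphic $4$-form $\zeta$, put $\|\zeta\|^2=\int_X\zeta\wedge\bar\zeta$.
The next lemma is an inequality in the opposite direction. Its proof adapts the
use of Yau's theorem made by Chiose, Xiao and Popovici (see \cite{P}).

\begin{Lem}\label{Yau}
Let $\zeta=\sum\sigma_i\wedge\sigma_i$, where the $\sigma_i$ are holomorphic
$2$-forms, and let $A$ be a K\"ahler class on a model of $X$. Then
\[
\|\zeta\|\le\sqrt{\frac6{A^4}}\,\sum_i(\sigma_i\wedge\bar\sigma_i)A^2.
\]
\end{Lem}

\begin{proof}
Let $dV$ be a smooth volume form of mass $1$ on the model, and let $\epsilon>0$.
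By Yau's theorem \cite{Y}, there is a K\"ahler form $\omega\in A$ with
\[
\frac{\omega^4}{24}=t(\zeta\wedge\bar\zeta+\epsilon\,dV),\qquad
t=\frac{A^4}{24(\|\zeta\|^2+\epsilon)}.
\]
At a point, write $\omega=\sqrt{-1}\sum dz_a\wedge d\bar z_a$. A form
$\sigma=\sum_{a<b}s_{ab}\,dz_a\wedge dz_b$ satisfies
\[
|\sigma\wedge\sigma|_\omega=2|s_{12}s_{34}-s_{13}s_{24}+s_{14}s_{23}|
\le\sum|s_{ab}|^2=\frac{\sigma\wedge\bar\sigma\wedge\omega^2/2}{\omega^4/24}.
\]
Since $|\zeta|^2_\omega\,\omega^4/24=\zeta\wedge\bar\zeta$, we obtain
\[
\frac12\sum_i(\sigma_i\wedge\bar\sigma_i)A^2
\ge\int|\zeta|_\omega\frac{\omega^4}{24}\ge\sqrt t\,\|\zeta\|^2.
\]
We conclude by letting $\epsilon\to0$.
\end{proof}

In the following proof, the choice of basis is the operator scaling of Gurvits
\cite{G}. The averaging in the last step was suggested by the entropy inequality
of Anari, Oveis Gharan and Vinzant \cite{AOV}.

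\begin{proof}[Proof of Theorem~\ref{main}]
If $\dim X\le3$, take $U_1=U_2=V$. If $\dim X>4$, the restriction to a smooth
four-dimensional complete intersection of very ample divisors is injective on
$2$-forms and $4$-forms by the Lefschetz theorem. So we may assume that
$\dim X=4$. Put $N=\dim V$ and $w=\dim(V\wedge V)$.

\medskip
\emph{Step 1.} Call a pair $(U_1,U_2)$ of subspaces of $V$ \emph{null} if
$U_1\wedge U_2=0$, and call $\dim U_1+\dim U_2$ its size. Let $d$ be the largest
size of a null pair. The pair $(0,V)$ shows that $d\ge N$.
Two null pairs $(U_1,U_2)$ and $(U_1',U_2')$ give two further null pairs
\begin{equation}\label{pairs}
(U_1\cap U_1',\,U_2+U_2'),\qquad(U_1+U_1',\,U_2\cap U_2')
\end{equation}
with the same total size. Choose $(U_1,U_2)$ of size $d$ with $\dim U_1$ minimal.
By \eqref{pairs} and symmetry, $U_1$ is contained in both members of every null
pair of size $d$. In particular $U_1\subset U_2$. We have to prove that
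$2N-d\le6\sqrt w$, and we use induction on $N$.

Suppose that $d>N$. Then $U_1\ne0$, and we choose a hyperplane $V'\subset V$
which does not contain $U_1$. Let $(U_1',U_2')$ be a null pair in $V'$ of the
largest size $d'$. Each pair in \eqref{pairs} has a member contained in $V'$,
hence has size at most $d-1$. Thus $d'\le d-2$, and by induction
\[
2N-d\le2(N-1)-d'\le6\sqrt w.
\]
From now on we assume that $d=N>0$, and we prove that $N^2\le36w$.

\medskip
\emph{Step 2.} For a basis $(\sigma_i)$ of $V$, put
\[
T=\sum_{i,j}\|\sigma_i\wedge\sigma_j\|^2
=\Bigl(\sum_i\sigma_i\wedge\bar\sigma_i\Bigr)^2.
\]
This number is invariant under unitary transformations of the basis.
Fix an auxiliary Hermitian metric on $V$, and consider the bases whose
determinant has absolute value $1$. We claim that $\inf T>0$.

After a unitary transformation, such a basis has the form $(\lambda_iu_i)$,
where $(u_i)$ is orthonormal, $\lambda_1\ge\dots\ge\lambda_N>0$ and
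$\prod\lambda_i=1$. There is an index $l$ with $\lambda_l\lambda_{N+1-l}\ge1$.
Then $\|u_i\wedge u_j\|^2\le T$ for $i\le l$ and $j\le N+1-l$.
If $T\to0$ along a sequence of bases, a subsequence converges to give a null
pair of size $N+1$. This proves the claim.

Let $\epsilon>0$. Take a basis $(\sigma_i)$ for which $T$ is sufficiently close
to its infimum, and from now on give $V$ the metric in which this basis is
orthonormal. Then
\begin{equation}\label{balance}
\rho(\sigma):=\sum_j\|\sigma\wedge\sigma_j\|^2
\le(1+\epsilon)\frac TN|\sigma|^2\qquad(\sigma\in V).
\end{equation}
Indeed, we may assume that the $\sigma_i$ diagonalize $\rho$.
Fix $l$, put $y_i=\delta_{il}-1/N$, and replace $\sigma_i$ by
$\exp(ty_i/2)\sigma_i$. The derivative of $T$ at $t=0$ is
$2(\rho(\sigma_l)-T/N)$. For $|t|\le1$, its second derivative is at most an
absolute constant times the initial value of $T$. So the first derivative tends
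to $0$ as $T$ approaches its infimum.

By Theorem~\ref{key}, there is a K\"ahler class $A$ on a model of $X$ for which
the positive Hermitian form
$G(\sigma)=\sqrt{6/A^4}\,(\sigma\wedge\bar\sigma)A^2$ on $V$ satisfies
\begin{equation}\label{trace}
\tr G\le(1+\epsilon)\sqrt{6T}.
\end{equation}

\medskip
\emph{Step 3.} Fix a volume form $dV$ on $X$. For $x\in X$, choose a
$(4,0)$-covector $\kappa_x$ with $\kappa_x\wedge\bar\kappa_x=dV_x$, and write
\[
(\sigma\wedge\sigma')(x)=q_x(\sigma,\sigma')\kappa_x.
\]
The symmetric bilinear form $q_x$ on $V$ has rank at most $6$, because it factors
through the fiber of $\Omega^2_X$. By Takagi's factorization, there is an
orthonormal basis $(u_i)$ of $V$, depending on $x$, such that
$q_x(u_i,u_j)=s_i\delta_{ij}$ with $s_i\ge0$. At most six of the $s_i$ are
nonzero.

The Hermitian form $\rho_x(\sigma)=\sum_j|q_x(\sigma,\sigma_j)|^2$ has
eigenvectors $u_i$ and eigenvalues $s_i^2$, and $\int\rho_x\,dV=\rho$.
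Consider the continuous functions
\[
p(x)=\tr\rho_x=\sum s_i^2,\qquad g(x)=\tr(\rho_xG)=\sum s_i^2G(u_i).
\]
By \eqref{balance} and \eqref{trace},
\[
\int p\,dV=T,\qquad\int g\,dV\le(1+\epsilon)^2\frac TN\sqrt{6T}.
\]

Define the function $b$ by $b\,dV=\sum\zeta_j\wedge\bar\zeta_j$, where
$(\zeta_j)$ is an orthonormal basis of $V\wedge V$. Then $\int b\,dV=w$, and
$|\zeta(x)/\kappa_x|^2\le b(x)\|\zeta\|^2$ for all $\zeta\in V\wedge V$.
For a fixed point $x$, we apply this to
\[
\zeta=\sum s_i^2\,u_i\wedge u_i.
\]
Lemma~\ref{Yau} gives $\|\zeta\|\le g(x)$. On the other hand,
$\zeta(x)/\kappa_x=\sum s_i^3\ge p(x)^{3/2}/\sqrt6$.
Hence $p^3\le6bg^2$ everywhere. By H\"older's inequality,
\[
T^3\le6\Bigl(\int b\,dV\Bigr)\Bigl(\int g\,dV\Bigr)^2
\le36(1+\epsilon)^4\frac{wT^3}{N^2}.
\]
Since $T>0$ and $\epsilon$ is arbitrary, $N^2\le36w$.

For the last assertion, take $V=H^0(X,\Omega^2_X)$. Then $U_1\wedge U_1=0$
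implies $U_1=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{volume}]
By the theorem of Hacon--McKernan, Takayama and Tsuji (see \cite{HM}), $v(X)$
has a positive lower bound depending only on $n$.
By \cite[Theorem 2.1]{CJ}, $v(X)\ge a\,h^{4,0}(X)-a'$ with constants $a>0$ and
$a'$ depending only on $n$. So we can choose $c_n$ such that
\[
c_n\sqrt{v(X)}\ge6\max\bigl\{1,\sqrt{h^{4,0}(X)}\bigr\}.
\]
Let $U$ be the space $U_1$ of Theorem~\ref{main} for $V=H^0(X,\Omega^2_X)$.
This proves the first assertion. Assume that $h^{2,0}(X)>2c_n\sqrt{v(X)}$.
Then $\dim U>h^{2,0}(X)/2>3$.

Choose $e_1,\dots,e_r\in U$ which form a basis of the span of $U$ over
$\mathbb C(X)$. Since $e_i\wedge e_i=0$, each $e_i$ is a product of two rational
$1$-forms, which span a plane $\Pi_i$ over $\mathbb C(X)$. Since
$e_i\wedge e_j=0$, any two of these planes meet in a line. Therefore either
$\Pi=\sum\Pi_i$ has dimension at most $3$, or all the planes contain a common
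line.

Suppose that $\dim\Pi\ge4$. Then $e_i=\eta\wedge\beta_i$ for a fixed rational
$1$-form $\eta$, and three of the $\beta_i$ are independent modulo $\eta$.
The $e_i$ are closed, so differentiation of $\eta\wedge e_i=0$ gives
$d\eta\wedge\eta\wedge\beta_i=0$. A $2$-form divisible by three independent
$1$-forms is zero. Applying this modulo $\eta$, we get $\eta\wedge d\eta=0$.
Thus $\eta$ defines a foliation as in (a).

Suppose that $\dim\Pi\le3$, so that $r\le3$. Write
$\sigma=\sum g_i(\sigma)e_i$ for $\sigma\in U$.
If $\xi$ is a rational vector field annihilated by $\Pi$, then the Lie
derivative along $\xi$ kills $U$ by Cartan's formula. Hence
$\xi(g_i(\sigma))=0$, and so $dg_i(\sigma)\in\Pi$.
The functions $g_i(\sigma)$ are affine coordinates of the evaluation map from
$X$ to the Grassmannian of $r$-dimensional quotients of $U$.
Its image $Y_0$ therefore has dimension $l\le3$, and $l\ge1$ because $\dim U>r$.

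After replacing $X$ by a smooth birational model, we factor this map into a
surjective morphism $f:X\to Y$ with connected fibers and a generically finite
morphism $Y\to Y_0$, where $Y$ is smooth and projective.
Let $L$ be the pull-back to $Y$ of the Pl\"ucker hyperplane class.
The map $\sigma\mapsto(g_i(\sigma))_i$ embeds $U$ into the sum of $r$ copies of
the span of the Pl\"ucker coordinates on $Y_0$. The degree of a nondegenerate
variety exceeds its codimension, so
\begin{equation}\label{degree}
h^{2,0}(X)<2\dim U\le6(L^l+3)\le24L^l.
\end{equation}

The pull-back of the universal quotient bundle is a subsheaf of $\Omega^2_X$
with determinant $f^*L$. By the theorem of Campana and P\u aun \cite{CP}, every
torsion-free quotient of a tensor power of $\Omega^1_X$ has pseudoeffective
determinant when $K_X$ is pseudoeffective. Since $c_1(\Omega^2_X)=(n-1)K_X$, it
follows that $(n-1)K_X-f^*L$ is pseudoeffective.

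Let $Y'\to Y$ be the double cover branched along a general member of $|10L|$,
and put $X'=X\times_YY'$. Both are smooth, and $X'\to Y'$ has the same general
fiber $F$ as $f$. The variety $F$ is of general type because $X$ is.
A general projection $Y\to\mathbb P^l$ shows that $K_Y+(l+1)L$ is effective.
Thus
\[
\begin{split}
v(Y')&=2\vol(K_Y+5L)\ge2L^l,\\
v(X')&=2\vol(K_X+5f^*L)\le2(5n)^nv(X).
\end{split}
\]
Kawamata's formula \cite{K} for a fiber space whose base and general fiber are
of general type gives $v(X')\ge\binom nl v(Y')v(F)$.
Therefore $L^l\,v(F)\le(5n)^nv(X)$, and (b) follows from \eqref{degree}.
\end{proof}

\begin{Rem}\label{sharp}
Let $X$ be a product of four curves of genus $g\ge1$. Then $h^{2,0}(X)=6g^2$ and
$h^{4,0}(X)=g^4$. A general linear form on
$H^0(X,K_X)=(\mathbb C^g)^{\otimes4}$ induces a nondegenerate pairing on
$H^0(X,\Omega^2_X)$, because each of its three $g^2\times g^2$ flattenings is
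invertible. So $U_1\wedge U_2=0$ implies $\codim U_1+\codim U_2\ge6g^2$, and
Theorem~\ref{main} is an equality. Multiplying by $n-4$ fixed curves of genus
$2$, we see that the order $\sqrt{v(X)}$ of the codimension in
Theorem~\ref{volume} is optimal for every $n\ge4$.
\end{Rem}

\begin{Rem}
If $\dim X\ge4$ and $h^{1,1}(X)=1$, then \eqref{HR} on a four-dimensional
complete intersection shows that $\sigma\wedge\sigma\ne0$ for $\sigma\ne0$.
Hence every such variety satisfies $36\,h^{4,0}\ge(h^{2,0})^2$.
\end{Rem}

\begin{Rem}
We do not know whether the foliation in (a) can be chosen with algebraic leaves.
Our argument rests on the signs of the Hodge--Riemann relations in degree $4$,
and it does not apply to threefolds or to forms of degree at least $3$.
\end{Rem}

\end{document}
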